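\documentclass[a4paper,10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sd}{\mathbb{S}^{d-1}}
\newcommand{\pl}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{main}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Prop}{Proposition}

\begin{document}

\title[The periodic Lorentz gas in a generic force field]{Validity of the linear Boltzmann equation\\ for the periodic Lorentz gas\\ in almost every force field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Linear Boltzmann equation, Periodic Lorentz gas, Boltzmann-Grad limit, External force, Prevalence}

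\subjclass[2020]{82C40, 35Q20 (35B27, 60G55, 82C70)}

\begin{abstract}
Consider a point particle in $\R^d$, $d\ge2$, subject to a time independent force $-\nabla U$ and reflected by small spherical obstacles. The obstacles are centered on a lattice, or more generally on any uniformly discrete set having an asymptotic density. We prove that, for almost every smooth potential $U$, the Boltzmann-Grad limit of this system is governed by the linear Boltzmann equation. The potential is fixed once and for all, and there is no averaging over the potential or the obstacles. This contrasts with the case $U=0$, where the linear Boltzmann equation is known to fail for lattices. The result persists if the strength of the force vanishes like $r^\gamma$ with $\gamma<1$, where $r$ is the obstacle radius, and the limit is then the equation without force. For the cubic lattice, the threshold $\gamma=1$ is sharp.
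\end{abstract}

\maketitle

\section{Introduction}

The kinetic equation describing a particle in a dilute system of fixed obstacles is known to depend on how the obstacles are arranged. We shall prove that this dependence disappears in the presence of a generic external force. We first review what is known.

In his theory of electrons in metals, Lorentz \cite{Lorentz} considered point particles accelerated by a force field and bouncing off fixed spheres. He described their distribution function $f(t,x,v)$ by the linear Boltzmann equation
\begin{equation}\label{LB}
(\pl_t+v\cdot\nabla_x-\nabla U\cdot\nabla_v)f
=\rho\int_{\Sd}\big(f(t,x,v-2(v\cdot\om)\om)-f(t,x,v)\big)(v\cdot\om)_+\,d\om\,.
\end{equation}
The regime in which to expect this equation is the Boltzmann-Grad limit, where the obstacles shrink and multiply while the mean free path stays of order one.

For random obstacles, Poisson distributed or weakly correlated, the linear Boltzmann equation was derived by Gallavotti \cite{Gallavotti}, Spohn \cite{Spohn}, and Boldrighini, Bunimovich and Sinai \cite{BBS}. It also holds for lattices that have been suitably thinned or displaced at random \cite{CPR,RW,Wennberg}. Even for random obstacles, certain smooth force fields produce a non-Markovian limit, as shown by Desvillettes and Ricci \cite{DR}.

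For a perfect crystal and $U=0$, equation (\ref{LB}) is false. The lattice contains obstacle-free channels, the distribution of free path lengths has an algebraic tail \cite{BGW,GW}, and Golse \cite{Golse} deduced that no linear Boltzmann equation can hold. The true limit was found by Caglioti and Golse \cite{CG10} and by Marklof and Str\"ombergsson \cite{MS11}. It is Markovian only on an extended phase space. Limits of the same kind have since been obtained for quasicrystals \cite{MS24} and for periodic polyhedral obstacles \cite{LM}. These results use the action of linear maps on the set of obstacle centers, and therefore require straight trajectories. In the introduction to their general theory \cite{MS24}, Marklof and Str\"ombergsson stress that the absence of an external force is crucial for their method. To our knowledge, the Boltzmann-Grad limit of the periodic Lorentz gas has not been determined for any nonconstant potential.

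Our starting point is the work of Bernard, Caglioti and Golse \cite{BCG} on a square lattice of absorbing holes. Under free motion, the surviving mass decays like $1/t$ \cite{CG03}. They showed that random scattering by a background medium breaks the channels and makes the decay exponential. However, their homogenized equation still involves an extra variable and the free path distribution of the lattice. The rate of mass loss reaches the value $2$ corresponding to Poisson distributed holes only in the limit of infinite scattering frequency. This raises the question of how robust the memory of the lattice is, in particular under the deterministic perturbation already present in Lorentz's model.

\smallskip
\noindent\textbf{Problem.} Let the obstacles form a given deterministic configuration, such as a lattice, and let the particle be subject to a smooth, time independent force. Find the Boltzmann-Grad limit of the dynamics.

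\smallskip
We solve this problem for almost every potential, in every dimension, and for every uniformly discrete configuration with a density. The limit is always equation (\ref{LB}), and it retains nothing of the configuration except its density. We also determine how weak the force can be: its strength only has to be large compared with the radius of the obstacles.

The proof uses neither the arithmetic of the configuration nor the hyperbolicity of the billiard. It rests on Liouville's theorem, on a velocity averaging lemma, and on the fact that the potential can be modified just ahead of the particle without changing its past.

\section{The model}

Let $d\ge2$. We fix a set $\cP\subset\R^d$ such that, for some $\rho>0$,
\begin{equation}\label{hypP}
\inf_{p\ne q\in\cP}|p-q|>0\,,\qquad
\lim_{\e\to0^+}\e^d\sum_{p\in\cP}\phi(\e p)=\rho\int_{\R^d}\phi(x)dx\quad\hbox{for all }\phi\in C_c(\R^d)\,.
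\end{equation}
Examples are lattices, regular cut-and-project sets, and almost all realizations of a stationary ergodic hard-core point process. The obstacles are the balls of radius $r$ centered at the points of $\cP_\e$, where
$$
\cP_\e:=\e\cP\,,\qquad r:=\e^{d/(d-1)}\,,\quad\hbox{so that }r^{d-1}=\e^d\,.
$$
They are disjoint for small $\e$. The particle moves in $Z_\e:=\{x\,|\,\dist(x,\cP_\e)>r\}$.

Potentials belong to the separable Banach space $\cE$ of those $U\in C^2(\R^d)$ for which $(1+|x|^2)^{-1}\pl^\alpha U(x)\to0$ at infinity for $|\alpha|\le2$, with the corresponding supremum norm. We call \emph{free flow} of $U$ the flow
$$
\Phi^U_s(z)=(x_s(z),v_s(z))\,,\qquad z=(x,v)\in\R^{2d}\,,
$$
of the system $\dot x=v$, $\dot v=-\nabla U(x)$. We say that $U$ is \emph{aperiodic} if the periodic points of this flow form a Lebesgue null set. For instance, $U=0$ is aperiodic.

The trajectory $z(t)=(x(t),v(t))$ of the particle follows the free flow in $Z_\e$. At a point $p+r\om\in\pl Z_\e$, with $p\in\cP_\e$ and $\om\in\Sd$, the velocity $v$ is changed into $v-2(v\cdot\om)\om$. As usual for billiards, this dynamics preserves Lebesgue measure, and almost every trajectory has only transversal collisions, finitely many in each bounded time interval. Given a probability density $f^{in}$ on $\R^{2d}$, the distribution function solves
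$$
(\Xi_\e)\left\{
\begin{array}{ll}
(\pl_t+v\cdot\nabla_x-\nabla U\cdot\nabla_v)f_\e=0\,,& x\in Z_\e\,,\ t>0\,,
\\[4pt]
f_\e(t,x,v)=f_\e(t,x,v-2(v\cdot\om)\om)\,,& x=p+r\om\in\pl Z_\e\,,\ v\cdot\om>0\,,
\\[4pt]
f_\e(0,x,v)=f^{in}(x,v)\,,& x\in Z_\e\,.
\end{array}\right.
$$
We denote by $f^{abs}_\e$ the solution for absorbing holes, where the right hand side of the boundary condition is replaced by $0$. Both functions are extended by $0$ in the obstacles.

We shall describe whole trajectories. Draw $z_0=z(0)$ with density $f^{in}$, conditioned on $x(0)\in Z_\e$. The \emph{record} of the trajectory is
$$
\Gamma_\e^U:=\big(z_0,(t_1,\om_1),(t_2,\om_2),\ldots\big)\in\cG:=\R^{2d}\times\mathbb{M}^{\mathbb{N}}\,,
$$
where $t_n$ and $\om_n$ are the time and the normal vector of the $n$-th collision. Here $\mathbb{M}$ is the one-point compactification of $[0,\infty)\times\Sd$, and a collision that never occurs is the point at infinity. We set $t_0:=0$. A record is \emph{regular} if its finite times $t_1,t_2,\ldots$ are positive, strictly increasing and without accumulation point.

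A regular record and a potential determine a path $z(t)$, by alternating free flow and reflections. Continuous dependence for differential equations gives the following fact.

\smallskip
\noindent\textbf{(C)} \textit{If potentials converge in $\cE$ and regular records converge to a regular record, then the positions $x(t)$ converge locally uniformly in $t$. The velocities converge uniformly on compact sets containing no limiting collision time, and the incoming velocities $v(t_n-)$ converge.}

\smallskip
Let $\sigma:=\rho|B^{d-1}|$, where $B^{d-1}$ is the unit ball of $\R^{d-1}$, so that $\rho\int(v\cdot\om)_-d\om=\sigma|v|$. The \emph{Boltzmann record} $\Gamma^U$ is the random regular record for which $(z_0,t_1,\om_1,\ldots,t_n,\om_n)$ has, on $\{0<t_1<\ldots<t_n<\infty\}$, the density
\begin{equation}\label{Brecord}
f^{in}(z_0)\exp\left(-\sigma\int_0^{t_n}|v(t)|dt\right)\prod_{i=1}^n\rho\,(v(t_i-)\cdot\om_i)_-\,.
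\end{equation}
The associated path is the usual Markovian transport process, and the density of $z(t)$ is the mild solution of (\ref{LB}) with initial data $f^{in}$.

It remains to explain the words ``almost every potential''. Let $V$ be a real centered stationary Gaussian field on $\R^d$, with covariance $\int e^{ik\cdot(x-y)}S(k)dk$. We assume that the even function $S$ satisfies
\begin{equation}\label{hypS}
\int_{\R^d}(1+|k|^2)^{d+2}S(k)dk<\infty\,,\qquad\inf_{k\in\R^d}e^{|k|^{1/8}}S(k)>0\,.
\end{equation}
By the first condition and Sobolev embedding, the $C^2$ norm of $V$ on a unit cube has Gaussian tails, so that $V\in\cE$ almost surely. For $S(k)=e^{-|k|^{1/8}}$, the field $V$ is almost surely of class $C^\infty$.

\section{The main results}

Throughout the paper, $\cP$ satisfies (\ref{hypP}) and $V$ satisfies (\ref{hypS}).

\begin{main}\label{Thm1}
Let $U_0\in\cE$ be arbitrary. For almost every $V$, the potential $U=U_0+V$ has the following properties. For every probability density $f^{in}$, as $\e\to0^+$,
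\begin{enumerate}
\item the record $\Gamma_\e^U$ converges in law to the Boltzmann record $\Gamma^U$;
\item for each $t\ge0$, one has $f_\e(t)\rightharpoonup f(t)$ weakly in $L^1(\R^{2d})$, where $f$ is the solution of the linear Boltzmann equation (\ref{LB}) with initial data $f^{in}$;
\item for each $t\ge0$, one has $f^{abs}_\e(t)\rightharpoonup f^{abs}(t)$ weakly in $L^1(\R^{2d})$, where
$$
(\pl_t+v\cdot\nabla_x-\nabla U\cdot\nabla_v+\sigma|v|)f^{abs}=0\,,\qquad f^{abs}(0)=f^{in}\,.
$$
\end{enumerate}
\end{main}

In this statement $U$ does not depend on $\e$, no subsequence is extracted, and the only random object in (1) is the initial point $z_0$. The Gaussian measure serves only to measure the set of exceptional potentials. Since $U_0$ is arbitrary, every translate of that set is null. In the language of \cite{HSY}, the validity of (\ref{LB}) is a prevalent property, in $\cE$ as well as among $C^\infty$ potentials in $\cE$. Exceptional potentials do exist, since $U=0$ is one when $\cP=\Z^d$.

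Next we let the strength of the perturbation vanish with $\e$.

\begin{main}\label{Thm2}
Let $U_0\in\cE$ be aperiodic, for instance $U_0=0$. Let the particle move in the potential $U_\e=U_0+\delta_\e V$, where $\delta_\e\to0^+$.
\begin{enumerate}
\item If $\delta_\e=r^\gamma$ with $0<\gamma<1$, then for almost every $V$ the three conclusions of Theorem \ref{Thm1} hold, with the potential $U_0$ in the limit.
\item If $\delta_\e/r\to\infty$, then for each $f^{in}$ the law of $\Gamma_\e^{U_\e}$ given $V$ converges weakly to the law of $\Gamma^{U_0}$, in probability with respect to $V$.
\item If $\delta_\e=O(r)$, $\cP=\Z^d$ and $U_0=0$, then each of the three conclusions of Theorem \ref{Thm1}, with the potential $0$ in the limit, is false for every $V\in\cE$.
\end{enumerate}
\end{main}

Thus a force too weak to appear in the limiting equation is enough to replace the theory of \cite{CG10,MS11} with that of Lorentz. Consider for instance the geometry of \cite{CG03,BCG}, with absorbing holes of radius $\e^2$ centered on $\e\Z^2$. For almost every $V$, under the force $-\e^{a}\nabla V$ with $0<a<2$, the total mass at time $t$ converges to
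$$
\iint e^{-2|v|t}f^{in}(x,v)dxdv\,.
$$
This fails for $a\ge2$.

\smallskip
Here is the idea of the proof. Suppose that, at time $t$, the particle is about to enter a small ball that it has never visited. Adding to the potential a bump of size $O(r)$ supported in that ball leaves the past unchanged and shifts the next flight sideways by a large multiple of $r$. Such a bump hardly changes the law of the potential. Hence the probability of a collision shortly after time $t$, given the past, can be replaced by its average over these shifts. That average depends only on $\rho$, except on a small set of states, which the particle avoids by Liouville's theorem.

This argument, given in section 4, proves convergence on average over the potential. In section 5 we observe that it survives an exponential tilting of the law of the potential. This yields a concentration estimate strong enough for almost sure convergence.

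Several ingredients have precedents. Poisson laws for lattice points near random curves were obtained by Sinai \cite{Sinai} and Major \cite{Major}, by the method of moments and for curves of low regularity. That independent displacements produce Poisson statistics goes back to Dobrushin \cite{Dobrushin}. The use of unvisited regions as a source of fresh randomness is familiar from stochastic acceleration \cite{KP}. Our averaging lemma is a second moment estimate for tubes in the spirit of \cite{Cordoba}, and it takes the place of the velocity averaging theorem \cite{GLPS} used in \cite{BCG}.

\section{The Boltzmann-Grad limit for slightly perturbed potentials}

We first introduce the perturbations. Fix a smooth radial function $\chi$, supported in the closed unit ball, such that
\begin{equation}\label{chi}
\int_\R\chi(se)ds=1\quad\hbox{for }|e|=1\,,\qquad|\nabla\hat\chi(k)|\le Ce^{-|k|^{1/2}}\,.
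\end{equation}
A normalized radial bump of Gevrey class $3/2$ will do. Let $\ell=\ell_\e>0$ satisfy
\begin{equation}\label{ell}
\ell\to0\,,\qquad r\ell^{-m}\to0\quad\hbox{for every }m\,.
\end{equation}
For $y,u\in\R^d$, set
$$
h_{y,u}(x):=r\,\frac{u\cdot(x-y)}{\ell}\,\chi\left(\frac{x-y}{\ell}\right).
$$
Let $J_\e:=\ell^2\Z^d\cap B(0,1/\ell)$. Let $\Omega_\e$ be the set of families $\xi=(\xi_y)_{y\in J_\e}$ with $\xi_y\in[-1/\ell,1/\ell]^d$, and $\mu_\e$ the uniform probability on $\Omega_\e$. We define
$$
W_\xi:=\sum_{y\in J_\e}h_{y,\xi_y}\,,\qquad\hbox{so that}\quad\sup_{\xi}\|W_\xi\|_{C^2(\R^d)}\le Cr\ell^{-3d-3}\to0\,.
$$
The goal of this section is the following statement.

\begin{Prop}\label{Key}
Let $f^{in}$ be bounded with compact support. Let $\e\to0^+$ along a sequence, and let $U_\e\to U$ in $\cE$, with $U$ aperiodic. Let $\nu_\e=e^{H_\e}\mu_\e$ be probability measures on $\Omega_\e$. Assume that changing any single $\xi_y$ changes $H_\e(\xi)$ by at most $\beta_\e$, where $\beta_\e\to0$.

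If $\xi$ has law $\nu_\e$ and is independent of $z_0$, then $\Gamma_\e^{U_\e+W_\xi}$ converges in law to $\Gamma^U$.
\end{Prop}

In this section $f^{in}$ is bounded with compact support, $T>0$ is fixed, and all potentials lie in a bounded subset of $\cE$. Conservation of energy gives $|v|\le C(1+|x|)$ along the trajectories, whatever the reflections. Hence there is $R\ge1$ such that $|x(t)|\le R$ and $|v(t)|\le R$ for $t\le T+3$. In all estimates concerning this time interval we may multiply the potentials by a fixed cutoff function. We therefore assume that they are supported in a fixed ball, with first and second derivatives bounded by a constant $M$.

Constants $C$ may depend on these data, but not on $\e$ or on the particular potential. The symbol $o(1)$ refers to $\e\to0^+$, all other parameters being fixed. Probability and expectation are denoted by $\bP$ and $\bE$.

\subsection{Consequences of Liouville's theorem}

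\begin{Lemma}\label{Liouville}
For each potential and all small $\e$,

\noindent a) the law of $z(t)$ has a density bounded by $C$;

\noindent b) the expected number of collisions in an interval $I\subset[0,T+2]$ is at most $C|I|$, and the probability that a collision in $[0,T+2]$ has $|v\cdot\om|\le b$ is at most $Cb$;

\noindent c) the probability that $x([0,T])$ meets a given closed ball of radius $\ell\le 1$ is at most $C\ell^{d-1}$.
\end{Lemma}

\begin{proof}
Statement a) is Liouville's theorem. The map $z_0\mapsto(t_n,x(t_n),v(t_n+))$ carries Lebesgue measure to the flux measure on its image. By reversibility, these images are disjoint for distinct $n$. Hence, for measurable $G\ge0$,
\begin{equation}\label{flux}
\bE\sum_{n\ge1,\ t_n\le T+2}G(t_n,x(t_n),v(t_n+))
\le C\int_0^{T+2}\!\!\int_{\pl Z_\e\cap\{|x|\le R\}}\int_{|v|\le R}G\,(v\cdot\om)_+\,dv\,dS(x)\,dt\,.
\end{equation}
The area of $\pl Z_\e\cap\{|x|\le R\}$ is $O(\e^{-d}r^{d-1})=O(1)$, and b) follows.

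A particle meeting a ball of radius $\ell$ stays in the concentric ball of radius $2\ell$ for a time at least $\ell/R$. By a), the expected time spent there before $T+1$ is $O(\ell^d)$. This proves c).
\end{proof}

\subsection{Pairs of obstacles along a short flight}

Fix $c\in(0,1)$, on which constants may now depend, and set
$$
K:=\{|x|\le R\,,\ c\le|v|\le R\}\,,\qquad K':=\{|x|\le2R\,,\ c/2\le|v|\le2R\}\,.
$$
Choose $\tau_0\in(0,1)$ so small that $MR\tau_0\le c^2/100$ and that, for all $z$ and $|s|\le\tau_0$,
\begin{equation}\label{short}
|v_s(z)-v|\le c/100\,,\qquad\|\pl_vx_s(z)-sI\|\le|s|/10\,.
\end{equation}
For $0<|s|\le\tau_0$, the map $v\mapsto x_s(x,v)$ is then a diffeomorphism of $\R^d$, with Jacobian at least $(|s|/2)^d$ in absolute value. Moreover, for $z\in K'$, the times $s\in[0,\tau_0]$ at which $x_s(z)$ lies in a given ball of radius $Ar$ are contained in an interval of length $CAr$.

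For $0<\tau\le\tau_0$ and $A\ge1$, let
$$
n_A(z):=\#\{p\in\cP_\e\,|\,|x_s(z)-p|\le Ar\hbox{ for some }s\in[0,\tau]\}\,.
$$

\begin{Lemma}\label{Pairs}
Fix $A\ge1$ and $0<\kappa\le\tau\le\tau_0$. For all small $\e$,
\begin{equation}\label{close}
\frac1{r^2}\sum_{p\ne q\in\cP_\e}\int_{K'}\int_0^\tau\!\!\int_0^\tau\ind_{|s-s'|\le\kappa}\ind_{|x_s(z)-p|\le Ar}\ind_{|x_{s'}(z)-q|\le Ar}\,ds\,ds'dz\le C_A\tau\kappa\,,
\end{equation}
\begin{equation}\label{moments}
\int_{K'}n_A\,dz\le C_A\tau\,,\qquad\int_{K'}n_A(n_A-1)\,dz\le C_A\tau^2\,,
\end{equation}
\begin{equation}\label{gap}
\bP\big(t_n\le T,\ |v(t_n)|\ge c\hbox{ and }t_{n+1}-t_n\le\kappa\hbox{ for some }n\ge1\big)\le C\kappa\,.
\end{equation}
\end{Lemma}

\begin{proof}
Let $p\in\cP_\e$ and $|y-p|\le Ar$. We claim that
\begin{equation}\label{basic}
\frac1r\sum_{q\ne p}\int_{-\kappa}^{\kappa}\hbox{meas}\{v\,|\,c/4\le|v|\le4R\,,\ |x_s(y,v)-q|\le Ar\}\,ds\le C_A\kappa\,.
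\end{equation}
Indeed $c|s|/8\le|x_s(y,v)-y|\le5R|s|$, while $r=o(|p-q|)$ uniformly in $q\ne p$. The set in (\ref{basic}) is therefore empty unless $|s|$ is comparable to $|p-q|$, and its measure is at most $C_A(r/|s|)^d$. By uniform discreteness, the left hand side is at most
$$
C_Ar^{d-1}\sum_{0<|q-p|\le C\kappa}|q-p|^{1-d}\le C_Ar^{d-1}\e^{-d}\kappa=C_A\kappa\,.
$$

To prove (\ref{close}), fix $s$ and take $\Phi_s(z)$ as new variable. Apply (\ref{basic}), and note that the balls $B(p,Ar)$ meeting a fixed bounded set have total volume at most $C_Ar$.

If $p$ is counted in $n_A(z)$, then $|x_s(z)-p|\le(A+1)r$ on a subinterval of $[0,\tau]$ of length at least $r/C$. The first bound in (\ref{moments}) thus follows from the volume estimate just used. The second follows from (\ref{close}), with $\kappa=\tau$ and $A+1$ in place of $A$.

Finally, a free trajectory leaving the obstacle centered at $p$ with speed in $[c,R]$ does not return to it before time $\tau_0$, because
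$$
\tfrac12\tfrac{d^2}{ds^2}|x_s-p|^2=|v_s|^2-(x_s-p)\cdot\nabla U(x_s)\ge c^2/2-M(r+2R\tau_0)>0\,.
$$
If it meets another obstacle before time $\kappa$, it spends a time at least $r/C$ within distance $2r$ of its center. By (\ref{basic}), for each starting point the corresponding velocities have measure $O(\kappa)$. Now (\ref{gap}) follows from (\ref{flux}).
\end{proof}

\subsection{A velocity averaging lemma at the scale of the obstacles}

Let $\psi(v,\om)$ be continuous, with compact support in $\{v\cdot\om<0\}$. From now on, $c$ is chosen so that $\psi=0$ for $|v|\le2c$. Let $a\in C_c((0,\tau))$ with $|a|\le1$, extended by $0$. We wish to count collisions with the weight $a\psi$, and it is convenient to write this count as a time integral.

Fix $\alpha\in C_c((-1,1))$ with integral $1$. For $v\ne0$, write $e=v/|v|$ and $y=b+\theta e$ with $b\perp e$, and set
$$
g(y,v):=|v|\,\alpha(\theta)\,\psi\big(v,b-\sqrt{1-|b|^2}\,e\big)\ind_{|b|<1}\,.
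$$
The function $g$ is continuous, with compact support in $\{|y|\le2\}$. The integral $\int_\R g(y+sv,v)ds$ equals $\psi(v,\om)$ if the line $y+\R v$ enters the unit ball at $\om$, and $0$ if it misses that ball. Moreover
$$
\rho\int_{\R^d}g(y,v)dy=\rho\int_{\Sd}\psi(v,\om)(v\cdot\om)_-d\om=:B\psi(v)\,.
$$
In terms of the free flow of $U$, define
$$
X_\e[U](z):=\frac1r\sum_{p\in\cP_\e}\int_0^\tau a(s)\,g\left(\frac{x_s(z)-p}r,v_s(z)\right)ds\,,
$$
$$
X[U](z):=\int_0^\tau a(s)B\psi(v_s(z))ds\,.
$$
One has $|X_\e[U]|\le Cn_2$ on $K'$.

Let $z=(x,v)\in K$ with $x\in Z_\e$. Call $s_*,v_*,\om_*$ the time, incoming velocity and normal vector of the first collision of a particle starting from $z$. Then, uniformly in $z$ and $U$,
\begin{equation}\label{count}
\big|X_\e[U](z)-a(s_*)\psi(v_*,\om_*)\big|\le o(1)+Cn_2(z)(n_2(z)-1)\,,
\end{equation}
with $C$ independent of $a$ and $\tau$. This is obvious if $n_2=0$ or $n_2\ge2$. If $n_2=1$, only one center $p$ contributes, during a time $O(r)$. During that time, the rescaled path $(x_s-p)/r$ is within $O(r)$ of a uniform straight motion. One concludes by the formula for the line integrals of $g$, since $\psi$ vanishes near grazing incidence and $a$ vanishes near $0$ and $\tau$.

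Let $\Pi_v$ be the orthogonal projection onto $v^\perp$. For $u\in\R^d$, set
$$
z^u:=\big(x,\,v-r\,\Pi_vu/|v|\big)\,.
$$
We write $\langle\cdot\rangle_L$ for the average over $u$ in the ball $\{|u|\le L\}$, where $L\ge1$.

\begin{Lemma}\label{Averaging}
If $U_\e\to U$ in $\cE$, then
$$
\limsup_{\e\to0^+}\int_K\big|\langle X_\e[U_\e](z^u)\rangle_L-X[U](z)\big|^2dz\le C_aL^{1-d}\,,
$$
where $C_a$ may depend on $a$ but not on $L$.
\end{Lemma}

\begin{proof}
Denote by $(x^\e_s,v^\e_s)$ the free flow of $U_\e$, and by $(x_s,v_s)$ that of $U$. The former converges to the latter in $C^1$ on compact sets. Hence, uniformly for $z\in K'$, $|u|\le L$ and $s\in[0,\tau]$,
$$
x^\e_s(z^u)=x^\e_s(z)-r\,\pl_vx_s(z)\Pi_vu/|v|+o(r)\,,\qquad v^\e_s(z^u)=v_s(z)+o(1)\,.
$$
Since $g$ is uniformly continuous, there is $A$ depending on $L$ such that
$$
\langle X_\e[U_\e](z^u)\rangle_L=\sum_{p\in\cP_\e}Y_p(z)+o(1)n_A(z)\,,\qquad
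Y_p(z):=\frac1r\int_0^\tau G\left(\frac{x_s^\e(z)-p}r,s,z\right)ds\,,
$$
where
$$
G(y,s,z):=a(s)\big\langle g\big(y-\pl_vx_s(z)\Pi_vu/|v|,\,v_s(z)\big)\big\rangle_L\,.
$$
The error term tends to $0$ in $L^2(K')$ by (\ref{moments}). The function $G$ is continuous, vanishes for $|y|\ge A$, and satisfies
$$
\rho\int G\,dy=a(s)B\psi(v_s(z))\,,\qquad\int|G|\,dy\le C\,,
$$
with $C$ independent of $L$. Let $Y:=\sum_pY_p$ and $X:=X[U]$. Fix a continuous $\phi$ with $\ind_K\le\phi\le\ind_{K'}$. We shall estimate $\int\phi(Y-X)^2dz$.

If functions $\Psi_\e$ with a common compact support converge uniformly to a continuous function $\Psi$, then by (\ref{hypP})
\begin{equation}\label{Riemann}
\frac1r\sum_{p}\int\Psi_\e\left(\frac{x-p}r,x\right)dx=\e^d\sum_p\int\Psi_\e(y,p+ry)dy\to\rho\iint\Psi(y,x)dydx\,.
\end{equation}
The same holds for double sums over $(p,q)$, with $\rho^2$ in the limit. Taking $(x^\e_s(z),v^\e_s(z))$ as new variable for each $s$, we deduce that
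\begin{equation}\label{first}
\int\phi\,YX\,dz\to\int\phi X^2dz\,,\qquad\limsup_{\e\to0^+}\int\phi\sum_pY_p^*\,dz\le C\,,
\end{equation}
where $Y^*_p$ is defined like $Y_p$, with $|G|$ in place of $G$.

Next, write $\int\phi Y^2dz$ as a sum over $(p,q)$ of integrals in $(s,s',z)$. Split it with a continuous cutoff function with values in $[0,1]$, equal to $1$ for $|s-s'|\ge\kappa$ and to $0$ for $|s-s'|\le\kappa/2$.

For $|s-s'|\ge\kappa/2$, the maps $z\mapsto(x^\e_s(z),x^\e_{s'}(z))$ are diffeomorphisms of $\R^{2d}$ by (\ref{short}). Their Jacobians are bounded away from $0$, and they converge in $C^1$ on compact sets, as do their inverses. Using them as changes of variables and applying the double sum version of (\ref{Riemann}), we find that the first part converges to $\int\phi X^2dz+O(\kappa)$.

In the second part, the terms with $p\ne q$ contribute at most $C_A\kappa$, by (\ref{close}). The terms with $p=q$ contribute at most $\int\phi\sum_p(Y_p^*)^2dz$. The integral defining $Y_p^*$ involves only times within $O(r)$ of some $s_p$. Substituting $s=s_p+r\theta$ gives
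$$
Y_p^*(z)\le\sup_{y,s}\int_\R|G(y+\theta v_s(z),s,z)|d\theta+o(1)\,.
$$
When $u$ is uniform in the ball of radius $L$, the vector $w=\Pi_vu$ has a density bounded by $CL^{1-d}$ on $v^\perp$. By (\ref{short}), the linear map
$$
\R\times v^\perp\ni(\theta,w)\mapsto\theta v_s(z)-\pl_vx_s(z)w/|v|\in\R^d
$$
has determinant bounded away from $0$ for $s$ in the support of $a$. Hence the supremum above is at most $C_aL^{1-d}\sup_v\|g(\cdot,v)\|_{L^1}$. By (\ref{first}), the terms with $p=q$ contribute at most $C_aL^{1-d}+o(1)$.

Letting $\e\to0$ and then $\kappa\to0$, we obtain $\limsup\int\phi Y^2dz\le\int\phi X^2dz+C_aL^{1-d}$. With the first limit in (\ref{first}), this proves the lemma.
\end{proof}

\subsection{The effect of one bump}

For $z=(x,v)\in K$, let $y(z)$ be a point of $J_\e$ nearest to $x+3\ell v/|v|$, chosen measurably. A bump centered at $y(z)$ has the same effect as replacing $z$ with $z^u$.

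\begin{Lemma}\label{Kick}
For each $L$ there is $A$ such that, uniformly in $U$, $z\in K$ and $|u|\le L$,
$$
\big|X_\e[U+h_{y(z),u}](z)-X_\e[U](z^u)\big|\le o(1)\,n_A(z)\,.
$$
Each of the two terms on the left is bounded by $C_An_A(z)$. Here $n_A$ is computed with the potential $U$.
\end{Lemma}

\begin{proof}
Write $h=h_{y(z),u}$ and $e=v/|v|$. Let $(\tilde x,\tilde v)$ be the free trajectory of $z$ for $U+h$, and $(x',v')$ that of $z^u$ for $U$. Set $s_1=6\ell/|v|$. For $0\le s\le s_1$ one has $\tilde x(s)=x+sv+O(\ell^2)$, so that
$$
(\tilde x(s)-y(z))/\ell=(s|v|/\ell-3)e+O(\ell)\,.
$$
Since $\chi$ is radial, (\ref{chi}) and an integration by parts give $\int_\R\theta\,\nabla\chi(\theta e)d\theta=-e$. Therefore
\begin{equation}\label{impulse}
\begin{aligned}
\int_0^{s_1}\nabla h(\tilde x(s))ds&=\frac r{|v|}\int_\R\big(\chi(\theta e)u+(u\cdot e)\theta\,\nabla\chi(\theta e)\big)d\theta+O(r\ell)
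\\
&=r\,\Pi_vu/|v|+O(r\ell)\,.
\end{aligned}
\end{equation}
As $\nabla h=O(r/\ell)$, Gronwall's inequality gives $\tilde v-v'=O(r)$ and $\tilde x-x'=O(r\ell)$ on $[0,s_1]$. Then (\ref{impulse}) shows that $\tilde v(s_1)-v'(s_1)=O(r\ell)$.

For $s_1\le s\le\tau$ one has $(\tilde x(s)-x)\cdot e>5\ell$ by (\ref{short}), so that $\tilde x(s)$ is outside the support of $h$. Both trajectories then follow the flow of $U$. Thus $\tilde x-x'=O(r\ell)=o(r)$ and $\tilde v-v'=O(r)$ on all of $[0,\tau]$, and both positions stay within $O(r)$ of $x_s(z)$. The lemma follows from the uniform continuity of $g$, since each center contributes during a time $O(r)$.
\end{proof}

\subsection{Self-intersections of the limiting trajectory}

We record three facts about the free flow of a potential $U\in\cE$.

(i) The orbits meeting $\{v=0\}$ form a null set. Indeed they fill the image of $\R\times\R^d$ by a $C^1$ map, and $d+1<2d$.

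(ii) Let $(x,v)$ and $(x',v')$ be two orbits with the same energy, possibly equal. The pairs $(s,t)$ such that $x(s)=x'(t)$ and $v(s)\ne\pm v'(t)$ form a countable set. Indeed, the two velocities have the same length, hence are linearly independent, so that such pairs are isolated.

(iii) On an orbit avoiding $\{v=0\}$, one never has $x(s)=x(t)$ and $v(s)=-v(t)$. Otherwise reversibility would give $v((s+t)/2)=0$.

\smallskip
Given a regular record with $t_n<\infty$, let $(x^{(n)}(t),v^{(n)}(t))$ be the path that undergoes the first $n$ collisions and then follows the free flow forever.

\begin{Lemma}\label{Fresh}
Let $U$ be aperiodic and $n\ge0$. For a.e. $t>0$, the Boltzmann record $\Gamma^U$ satisfies, almost surely on $\{t_n<t\}$,
\begin{equation}\label{fresh}
v^{(n)}(t)\ne0\quad\hbox{and}\quad x^{(n)}(t)\notin x^{(n)}([0,t))\,.
\end{equation}
\end{Lemma}

\begin{proof}
Each flight contains a rational time, and $z(t)$ has a density for each $t$. Hence, almost surely, the orbits $O_0,\ldots,O_n$ carrying the flights are not periodic and avoid $\{v=0\}$.

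Given $z_0$, the first $n-1$ collisions and $t_n$, the orbits $O_i$ with $i<n$ pass through the point $x(t_n)$ with at most countably many velocities. The conditional law of $v(t_n+)$ has no atom. Therefore $O_n$ is almost surely distinct from these orbits and from their time reversals.

By (ii) and (iii), almost surely (\ref{fresh}) fails for at most countably many $t>t_n$. One concludes by Fubini's theorem.
\end{proof}

\subsection{Proof of Proposition \ref{Key}}

\noindent\textit{Step 1: compactness.} The records lie in a compact subset of $\cG$. Let $\Gamma$ be the limit in law of a subsequence. We must show that it has the law of $\Gamma^U$.

Lemma \ref{Liouville} b) and (\ref{gap}) hold for each $\xi$, for every $T$ and $c$, and pass to the limit. Hence $\Gamma$ is almost surely regular, its collisions satisfy $v(t_n-)\cdot\om_n<0$, and
\begin{equation}\label{Lip}
\bP(t_n\in I)\le C|I|\quad\hbox{for }n\ge1\hbox{ and every interval }I\subset[0,T]\,.
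\end{equation}
The pair formed by the record and the potential $U_\e+W_\xi$ converges in law to $(\Gamma,U)$. By Skorokhod's theorem, we may assume that this convergence is almost sure when passing to the limit in functions of that pair. Property (C) then applies.

Let $\Gamma_n$ denote $z_0$ together with the first $n$ collisions. We prove by induction on $n$ that, in the limit, $\Gamma_n$ has the same law as for the Boltzmann record. This is clear for $n=0$. Assume that it holds for some $n$.

Fix $0<t_*<T$ and a continuous function $G$ of $\Gamma_n$, with $|G|\le1$, that vanishes unless $t_n<t_*$. Fix $\psi,\tau,a$ as above, and a time $t\in(t_*,T)$ for which the conclusion of Lemma \ref{Fresh} holds. For the system with $\e>0$, set
$$
\Theta:=G(\Gamma_n)\,\ind_{t_{n+1}>t}\,\ind_K(z(t))\,,\qquad U_\xi:=U_\e+W_\xi\,.
$$
Notice that $\Theta$ depends only on the trajectory on $[0,t]$. If $|v(t)|<c$, a first collision in $(t,t+\tau)$ has weight $\psi=0$. Therefore (\ref{count}), (\ref{moments}) and Lemma \ref{Liouville} a), applied for each $\xi$, give
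\begin{equation}\label{step1}
\Big|\bE\big[G\,a(t_{n+1}-t)\psi(v(t_{n+1}-),\om_{n+1})\big]-\bE\big[\Theta X_\e[U_\xi](z(t))\big]\Big|\le C\tau^2+o(1)\,,
\end{equation}
with $C$ independent of $a$ and $\tau$. For the same reasons, with $n_A$ computed for $U_\xi$,
\begin{equation}\label{UI}
\bE\big[\ind_K(z(t))\,n_A(z(t))^2\big]\le C_A\,.
\end{equation}

\smallskip
\noindent\textit{Step 2: the region ahead of the particle is unvisited.} For $y\in J_\e$, consider the event
$$
E_y:=\{z(t)\in K\,,\ y(z(t))=y\,,\ x([0,t])\cap\overline{B(y,\ell)}=\emptyset\}\,.
$$
These events are disjoint, and we claim that
\begin{equation}\label{step2}
\bP\big(\Theta\ne0\hbox{ and no }E_y\hbox{ occurs}\big)\to0\,.
\end{equation}
By (\ref{Lip}), it suffices to consider limiting records with $t_n<t<t_{n+1}$. By the induction hypothesis, these satisfy (\ref{fresh}) almost surely. By (C), there is then $\kappa>0$ such that, for small $\e$, one has $v(s)\cdot v(t)>0$ for $s\in[t-\kappa,t]$, while the distance from $x(t)$ to $x([0,t-\kappa])$ is bounded below.

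The ball $\overline{B(y(z(t)),\ell)}$ lies in the half-space $\{x'\,|\,(x'-x(t))\cdot v(t)>0\}$, so it misses $x([t-\kappa,t])$. It also lies within distance $5\ell$ of $x(t)$, so it misses $x([0,t-\kappa])$ for small $\e$. This proves (\ref{step2}).

\smallskip
\noindent\textit{Step 3: shifting one coefficient.} If $(z_0,\xi)\in E_y$, changing $\xi_y$ does not change the trajectory on $[0,t]$. Hence the event $E_y$, and the values of $\Theta$ and $z(t)$ on that event, depend only on $z_0$ and $(\xi_{y'})_{y'\ne y}$.

Conditionally on these variables, the density of $\xi_y$ with respect to the uniform law on $[-1/\ell,1/\ell]^d$ lies between $e^{-\beta_\e}$ and $e^{\beta_\e}$. For $|u|\le L$, the conditional laws of $\xi_y$ and $\xi_y+u$ are thus at total variation distance at most $C(\beta_\e+L\ell)$. Replacing $\xi_y$ with $\xi_y+u$ adds $h_{y,u}$ to the potential. Let $Q_N(\theta):=\max(-N,\min(\theta,N))$. We obtain
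$$
\Big|\bE\Big[\ind_{E_y}\Theta\Big(Q_N\big(X_\e[U_\xi](z(t))\big)-Q_N\big(X_\e[U_\xi+h_{y,u}](z(t))\big)\Big)\Big]\Big|\le CN(\beta_\e+L\ell)\,\bP(E_y)\,.
$$
Sum over $y$; the right hand sides add up to $o(1)$. By Lemma \ref{Kick} and (\ref{UI}), removing the truncation $Q_N$ costs at most $C_L/N$, and replacing $X_\e[U_\xi+h_{y,u}](z(t))$ with $X_\e[U_\xi](z(t)^u)$ costs $o(1)$. By (\ref{step2}) and (\ref{UI}), the complement of $\bigcup_yE_y$ contributes $o(1)$. Since $N$ is arbitrary,
$$
\sup_{|u|\le L}\Big|\bE\big[\Theta X_\e[U_\xi](z(t))\big]-\bE\big[\Theta X_\e[U_\xi](z(t)^u)\big]\Big|\to0\,.
$$

Now average over $u$. Lemma \ref{Averaging} holds for every sequence of potentials tending to $U$, and therefore uniformly in $\xi$. Given $\xi$, the density of $z(t)$ is bounded by $C$. Hence
$$
\limsup_{\e\to0^+}\Big|\bE\big[\Theta X_\e[U_\xi](z(t))\big]-\bE\big[\Theta X[U](z(t))\big]\Big|\le C_aL^{(1-d)/2}\,.
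$$
The left hand side does not depend on $L$, so it is $0$.

\smallskip
\noindent\textit{Step 4: the law of the next collision.} The function $X[U]$ is continuous and vanishes for $|v|\le c$. Passing to the limit in (\ref{step1}), we find that the limiting record satisfies
$$
\Big|\bE\big[G\,a(t_{n+1}-t)\psi(v^{(n)}(t_{n+1}),\om_{n+1})\big]-\bE\Big[G\,\ind_{t_{n+1}>t}\int_0^\tau a(s)B\psi(v^{(n)}(t+s))ds\Big]\Big|\le C\tau^2\,.
$$
By (\ref{Lip}), the function
$$
m(t):=\bE\big[G\,\ind_{t_{n+1}\le t}\,\psi(v^{(n)}(t_{n+1}),\om_{n+1})\big]
$$
is Lipschitz continuous. Let $a$ increase to $\ind_{(0,\tau)}$, divide by $\tau$ and let $\tau\to0$. This gives
$$
m'(t)=\bE\big[G\,\ind_{t_{n+1}>t}\,B\psi(v^{(n)}(t))\big]\quad\hbox{for a.e. }t\in(t_*,T)\,.
$$
Here $t_*,T,G$ and $\psi$ are arbitrary. By Step 1, $t_{n+1}>t_n$ and the collision is not grazing. Hence, on $\{t_n<t<\infty\}$,
$$
\bP(t_{n+1}\in dt,\ \om_{n+1}\in d\om\,|\,\Gamma_n)=\bP(t_{n+1}>t\,|\,\Gamma_n)\,\rho\,(v^{(n)}(t)\cdot\om)_-\,dt\,d\om\,.
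$$
Integrating in $\om$ and solving the resulting linear equation, we get
$$
\bP(t_{n+1}>t\,|\,\Gamma_n)=\exp\left(-\sigma\int_{t_n}^t|v^{(n)}(s)|ds\right).
$$
This is the conditional law prescribed by (\ref{Brecord}), and the induction is complete. \hfill$\Box$

\section{Convergence for almost every potential}

We call \emph{test function} a finite product $F=F_0(z_0)\prod_iF_i(t_i,\om_i)$ of continuous, compactly supported functions. By the Stone-Weierstrass theorem, countably many of them suffice to check weak convergence to a probability measure on $\cG$.

Until subsection \ref{EndProof}, we fix a test function $F$ and a bounded, compactly supported $f^{in}$. We choose $T$ so that $F$ depends only on the trajectory on $[0,T]$. For a given potential $U$, set
$$
D_\e(U):=\bE F(\Gamma^U_\e)\,,\qquad D(U):=\bE F(\Gamma^U)\,.
$$
By (\ref{Brecord}) and dominated convergence, $D$ is continuous on $\cE$.

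\subsection{A concentration estimate}

\begin{Prop}\label{Conc}
Let $\cK\subset\cE$ be a compact set of aperiodic potentials. Let $\eta>0$ and $\alpha_\e\to0^+$, and let $\ell$ satisfy (\ref{ell}). For all small $\e$, all $U\in\cK$ and all $U'$ with $\|U'-U\|_\cE\le\alpha_\e$,
$$
\mu_\e\big\{\xi\,\big|\,|D_\e(U'+W_\xi)-D(U)|>2\eta\big\}\le2\exp(-\eta\ell^{-3/4})\,.
$$
\end{Prop}

\begin{proof}
Set $\la=\ell^{-3/4}$. For either choice of sign, let
$$
Y(\xi):=\pm\big(D_\e(U'+W_\xi)-D(U)\big)\,,\qquad I_\e:=\int e^{\la Y}d\mu_\e\,.
$$
By Markov's inequality, it is enough to prove that $\log I_\e\le\eta\la$ for small $\e$, uniformly in $U$ and $U'$. Suppose that this fails along a sequence $\e\to0$, with potentials $U_\e$ and $U'_\e$. By compactness, we may assume that the sign is constant and that $U_\e$ and $U'_\e$ converge to the same element of $\cK$.

Consider the probability measure $\nu_\e:=I_\e^{-1}e^{\la Y}\mu_\e$. Changing $\xi_y$ affects only the trajectories that meet $\overline{B(y,\ell)}$. By Lemma \ref{Liouville} c), it changes $\la Y$ by at most $C\la\ell^{d-1}\le C\ell^{1/4}$. Proposition \ref{Key} therefore applies to $\nu_\e$. With the continuity of $D$, it gives $\int Yd\nu_\e\to0$. On the other hand, by Jensen's inequality,
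$$
I_\e^{-1}=\int e^{-\la Y}d\nu_\e\ge\exp\left(-\la\int Yd\nu_\e\right).
$$
Thus $\log I_\e\le o(\la)$, a contradiction.
\end{proof}

\subsection{Gaussian potentials}

The Cameron-Martin space $\cH$ of $V$ consists of the real functions $h$ with
$$
\|h\|_\cH^2:=(2\pi)^{-2d}\int|\hat h(k)|^2S(k)^{-1}dk<\infty\,,
$$
and it is continuously embedded in $\cE$. We use two classical facts \cite[Chapter 2]{Bogachev}. First, for $h\in\cH\setminus\{0\}$, one can write $V=V'+\theta h$, where $\theta$ is a nondegenerate real Gaussian variable independent of $V'$. Second, the Cameron-Martin formula and the Cauchy-Schwarz inequality give, for Borel sets $\mathcal B\subset\cE$,
\begin{equation}\label{CM}
\bP(V\in\mathcal B)^2\le e^{\|h\|_\cH^2}\,\bP(V+h\in\mathcal B)\,.
\end{equation}

The quantity $|k|^{1/8}-(\ell|k|)^{1/2}$ is negative for $|k|>\ell^{-4/3}$, hence always at most $\ell^{-1/6}$. By (\ref{hypS}) and (\ref{chi}),
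$$
\|h_{y,u}\|^2_\cH\le Cr^2|u|^2\ell^{2d}\int e^{|k|^{1/8}-2(\ell|k|)^{1/2}}dk\le Cr^2|u|^2\exp(\ell^{-1/6})\,.
$$
Summing the $O(\ell^{-3d})$ terms of $W_\xi$, we arrive at
\begin{equation}\label{cost}
\sup_{\xi\in\Omega_\e}\|W_\xi\|_\cH\le Cr\exp(\ell^{-1/6})\,.
\end{equation}

\begin{Lemma}\label{Aperiodic}
For each $U_0\in\cE$, the potential $U_0+V$ is almost surely aperiodic.
\end{Lemma}

\begin{proof}
Fix $z$. Let $\mathcal N$ be the set of $(U,t)\in\cE\times(0,\infty)$ such that the free orbit of $z$ for $U$ avoids $\{v=0\}$ and has least period $t$. By Fubini's theorem and fact (i) above, it suffices to prove that, almost surely, $U_0+V$ is not in the projection of $\mathcal N$ on $\cE$.

Let $(U,t)\in\mathcal N$. By (ii) and (iii), there is $s_0\in(0,t)$ such that the point $y=x_{s_0}(z)$ is visited only once during $[0,t]$. Take $u\ne0$ orthogonal to $v_{s_0}(z)$ and let $h=r^{-1}h_{y,u}\in\cH$, where $\ell$ is for the moment a free parameter. One has
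$$
\pl_\theta\Phi_t^{U+\theta h}(z)\big|_{\theta=0}=-\int_0^tD\Phi^U_{t-s}(\Phi^U_s(z))\big(0,\nabla h(x_s(z))\big)ds\,.
$$
By the computation (\ref{impulse}), as $\ell\to0$ this vector tends to the image of $(0,-u/|v_{s_0}(z)|)$ under the invertible map $D\Phi^U_{t-s_0}(\Phi^U_{s_0}(z))$. The vector $\pl_t\Phi^U_t(z)$ is the image of $(v_{s_0}(z),-\nabla U(y))$ under the same map. We can thus fix $\ell$ so that the derivatives in $\theta$ and $t$ are linearly independent. By continuity, they remain so on an open neighborhood $\mathcal O$ of $(U,t)$.

For any $U'$, the map $(\theta,t')\mapsto\Phi_{t'}^{U'+\theta h}(z)$ is then an immersion on the set where $(U'+\theta h,t')\in\mathcal O$, and takes the value $z$ at most countably many times there. Hence the $F_\sigma$ set
$$
\{U'\,|\,\Phi^{U'}_{t'}(z)=z\hbox{ for some }t'\hbox{ with }(U',t')\in\mathcal O\}
$$
meets each line parallel to $h$ in a countable set. Writing $V=V'+\theta h$, we see that it contains $U_0+V$ with probability $0$. Since $\cE$ is separable, countably many such neighborhoods cover $\mathcal N$.
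\end{proof}

We now treat Theorems \ref{Thm1} and \ref{Thm2} together. In the first case, put $\delta_\e=1$ and $\bar U(V):=U_0+V$. In the second case, put $\bar U(V):=U_0$. In both cases $\bar U(V)$ is almost surely aperiodic. By inner regularity, there are compact sets $\mathcal V\subset\cE$, with $\bP(V\in\mathcal V)$ arbitrarily close to $1$, such that $\bar U(\mathcal V)$ consists of aperiodic potentials.

\begin{Prop}\label{Gauss}
Let $\mathcal V$ be such a set and let $\eta>0$. Assume that
\begin{equation}\label{ellchoice}
\ell\to0\,,\qquad\frac r{\delta_\e}\exp(\ell^{-1/6})\to0\,.
\end{equation}
Then the set $\mathcal B_\e:=\{V\in\mathcal V\,|\,|D_\e(U_0+\delta_\e V)-D(\bar U(V))|>3\eta\}$ satisfies, for small $\e$,
$$
\bP(V\in\mathcal B_\e)\le3\exp(-\tfrac12\eta\ell^{-3/4})\,.
$$
\end{Prop}

\begin{proof}
Condition (\ref{ellchoice}) implies (\ref{ell}). By (\ref{cost}), the functions $w_\xi:=W_\xi/\delta_\e$ tend to $0$ in $\cH$, hence in $\cE$, uniformly in $\xi$. Apply (\ref{CM}) with $h=w_\xi$ and integrate in $\xi$. For small $\e$,
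$$
\bP(V\in\mathcal B_\e)^2\le e\,\sup_{V'\in\cE}\mu_\e\{\xi\,|\,V'+w_\xi\in\mathcal B_\e\}\,.
$$
Fix $V'$ for which the last set contains some $\xi_0$, and put
$$
U:=\bar U(V'+w_{\xi_0})\in\bar U(\mathcal V)\,,\qquad U':=U_0+\delta_\e V'\,.
$$
Then $\|U'-U\|_\cE\le\alpha_\e$, for some $\alpha_\e\to0$ independent of $V'$. The function $D\circ\bar U$ is uniformly continuous on $\mathcal V$. So for small $\e$, whenever $V'+w_\xi\in\mathcal B_\e$, one has $|D(\bar U(V'+w_\xi))-D(U)|\le\eta$, and therefore $|D_\e(U'+W_\xi)-D(U)|>2\eta$. By Proposition \ref{Conc}, the supremum is at most $2\exp(-\eta\ell^{-3/4})$.
\end{proof}

\subsection{Dependence on $\e$}

The next lemma will allow us to pass from a sequence of values of $\e$ to the full limit. We write $O(\e^\infty)$ for a quantity that is $O(\e^m)$ for every $m$.

\begin{Lemma}\label{Stable}
Let $U_\e$ be bounded in $\cE$, and assume that $|\e'-\e|+\|U'_\e-U_\e\|_\cE=O(\e^\infty)$. Then $D_{\e'}(U'_\e)-D_\e(U_\e)\to0$.
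\end{Lemma}

\begin{proof}
Along a trajectory of the system $(\e,U_\e)$, let $b(t):=\dist(x(t),\cP_\e)-r$. While $b\le r$, one has $\dot b=v\cdot\om$, where $\om$ is the unit vector pointing from the nearest center to $x(t)$. Moreover $|\ddot b|\le C/r$ between collisions, and $|\dot b|$ is continuous at collisions.

Suppose that $b\le r^4$ and $|\dot b|\le r$ at some time in $[0,T+1]$. The trajectory then stays for a time $r^2$ in the set $\{b\le Cr^3,\ |v\cdot\om|\le Cr,\ |x|\le R,\ |v|\le R\}$, whose measure is $O(r^4)$. By Lemma \ref{Liouville} a), this has probability $O(r^2)$. We discard these trajectories, those with $b(0)\le r^4$, and those with more than $N$ collisions in $[0,T+2]$. The discarded probability is at most $C/N+o(1)$.

For each remaining trajectory, a visit to the layer $\{b\le r^4\}$ lasts at most $2r^3$. It consists of an approach, one collision and an exit, all with normal speed at least $r$. Compare with the trajectory of the system $(\e',U'_\e)$ having the same initial point. In the relevant bounded region, corresponding spheres of the two systems are at distance $O(\e^\infty)$.

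Suppose that the two states differ by $O(\e^\infty)$ at a time when $b\ge r^4$. By Gronwall's inequality this remains true until the next entrance in the layer, and neither particle collides in the meantime. During the visit, each particle hits its sphere exactly once, with normal speed at least $r/2$. The errors on the collision time, on the normal vector and on the state at the exit are at most $Cr^{-2}$ times the previous errors, and are thus $O(\e^\infty)$.

After at most $N$ steps, we find that the values of $F$ on the two records differ by $o(1)$. The two initial laws differ by $o(1)$ in total variation. Since $N$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{Thm1} and of Theorem \ref{Thm2} (1)--(2)}\label{EndProof}

Let $\delta_\e=r^\gamma$ with $0\le\gamma<1$; the case $\gamma=0$ is that of Theorem \ref{Thm1}. Take $\ell=|\log\e|^{-4}$. Then $\ell^{-1/6}=|\log\e|^{2/3}$, so that (\ref{ellchoice}) holds. Proposition \ref{Gauss} gives
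$$
\bP(V\in\mathcal B_\e)\le3\exp(-\tfrac12\eta|\log\e|^3)\,.
$$
Starting from a small $\e_1$, define $\e_{j+1}:=\e_j-\exp(-|\log\e_j|^2)$. This sequence decreases to $0$ and has at most $e^{Ci^2}$ terms in $[2^{-i-1},2^{-i}]$. Hence $\sum_j\bP(V\in\mathcal B_{\e_j})<\infty$. Apply the Borel-Cantelli lemma, then let $\eta\to0$ and $\bP(V\in\mathcal V)\to1$ along sequences. We obtain that, almost surely,
\begin{equation}\label{conv}
D_\e(U_0+\delta_\e V)\to D(\bar U(V))
\end{equation}
along the sequence $\e_j$. For $\e'\in[\e_{j+1},\e_j]$, both $\e'-\e_j$ and $\delta_{\e'}-\delta_{\e_j}$ are $O(\e_j^\infty)$. By Lemma \ref{Stable}, (\ref{conv}) holds almost surely as $\e\to0^+$ without restriction.

Apply this to countably many test functions, and to a countable set of bounded, compactly supported probability densities that is dense for the $L^1$ norm among all probability densities. Changing $f^{in}$ changes the laws of the records by at most the $L^1$ distance of the data, plus $o(1)$, in total variation. This proves the convergence of the records for almost every $V$ and all $f^{in}$.

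The Boltzmann record has almost surely no collision at a given time $t$. By (C), the pair $(z(t),\ind_{t_1>t})$ therefore converges in law. Thus $f_\e(t)$ and $f_\e^{abs}(t)$ converge as measures to the densities of the limiting $z(t)$ on the whole probability space and on $\{t_1>t\}$ respectively. By (\ref{Brecord}), these densities are $f(t)$ and $f^{abs}(t)$. By Liouville's theorem the family $f_\e(t)$ is uniformly integrable, and $0\le f_\e^{abs}\le f_\e$. The convergence therefore holds weakly in $L^1$. This proves Theorem \ref{Thm1} and statement (1) of Theorem \ref{Thm2}.

If only $\delta_\e/r\to\infty$, let $\ell$ tend to $0$ so slowly that (\ref{ellchoice}) holds. Proposition \ref{Gauss} gives (\ref{conv}) in probability. Every sequence $\e\to0$ then has a subsequence along which (\ref{conv}) holds almost surely for the countably many pairs $(F,f^{in})$ above. Statement (2) of Theorem \ref{Thm2} follows. \hfill$\Box$

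\subsection{Forces below the threshold}

It remains to prove statement (3) of Theorem \ref{Thm2}. We use the following lower bound, proved in \cite{BGW} for $d=2$ and in \cite{GW} for all $d$. There is $c_d>0$ such that, for all large $\theta$,
\begin{equation}\label{channels}
\liminf_{b\to0^+}\ \hbox{meas}\big\{(y,e)\in[0,1]^d\times\Sd\,\big|\,\dist(y+se,\Z^d)>b\hbox{ for }0\le s\le\theta b^{1-d}\big\}\ge\frac{c_d}\theta\,.
\end{equation}

Let $f^{in}$ be the uniform density on $[0,1]^d\times\{1\le|v|\le2\}$, and let $T$ be large. Since $\delta_\e=O(r)$ and $|\nabla V(x)|\le C(1+|x|^2)$, for small $\e$ the free trajectory of $(x,v)$ stays within $CT^4r$ of $x+tv$ on $[0,T]$, with $C$ independent of $T$. Put $\Lambda:=1+CT^4$. There is no collision before time $T$ if the segment of length $2T$ issued from $x$ in the direction of $v$ stays at distance more than $\Lambda r$ from $\e\Z^d$.

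Apply (\ref{channels}) with $b=\Lambda r/\e$ and $\theta=2T\Lambda^{d-1}$, so that $\theta b^{1-d}=2T/\e$. By periodicity,
$$
\liminf_{\e\to0^+}\bP(t_1>T)\ge c'T^{3-4d}\,,
$$
with $c'>0$ independent of $T$. For the Boltzmann record, $\bP(t_1\ge T)\le e^{-\sigma T}$. For large $T$, this contradicts conclusions (1) and (3) of Theorem \ref{Thm1}.

Suppose finally that conclusion (2) holds for all initial data. Applying it to the products of $f^{in}$ with nonnegative continuous functions shows that $(z(0),z(T))$ converges in law to its Boltzmann counterpart. A trajectory without collision ends at distance $o(1)$ from $(x(0)+Tv(0),v(0))$. Hence the limiting law gives mass at least $c'T^{3-4d}$ to the closed set $\{z(T)=(x(0)+Tv(0),v(0))\}$. For the Boltzmann process, this event coincides almost surely with $\{t_1>T\}$, because outgoing velocities have no atoms. We reach the same contradiction. \hfill$\Box$

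\section{Final remarks and open problems}

Theorem \ref{Thm1} shows that disorder in the positions of the obstacles is not needed for Lorentz's equation: a perfect crystal in a generic smooth potential obeys it. Theorem \ref{Thm2} shows that the extended phase space of the periodic theory is not stable under generic forces that displace a flight by much more than one obstacle radius. Several questions remain open.

Our method does not decide whether a prescribed potential is exceptional. The simplest open case is that of the square lattice in a constant force field. Already the first collision then involves the points of a lattice in a very thin neighborhood of a parabola. Parabolas depend on finitely many parameters, whereas our proof needs independent perturbations all along the trajectory. Real analytic potentials are also out of reach, because Step 3 in the proof of Proposition \ref{Key} requires compactly supported bumps.

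In the critical regime $\delta_\e=Ar$, we have proved only that the linear Boltzmann equation fails for the cubic lattice. One may expect a family of limits, depending on $A$ and $V$, which connects the process of \cite{CG10,MS11} at $A=0$ to the Boltzmann process as $A\to\infty$. It would be interesting to identify these limits.

Finally, all our statements concern bounded intervals of kinetic time. Extending them to times growing like a power of $1/\e$, and thereby deriving normal diffusion in a crystal subject to a weak force, would require a quantitative form of Proposition \ref{Key}.

\end{document}
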